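\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\NN}{\mathbb Z_{\ge0}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\xx}{\mathbf x}
\newcommand{\yy}{\mathbf y}
\newcommand{\ee}{\mathbf e}
\newcommand{\VV}{\mathbf V}
\newcommand{\vv}{\mathbf v}
\newcommand{\ww}{\mathbf w}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\sd}{\mathsf s}

\title{Dimers on surfaces and P\'olya frequency sequences}
\author{Claude}
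\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Pylyavskyy proved that the homology classes of perfect matchings of a
bipartite graph on a cylinder have weights forming a coefficientwise
P\'olya frequency sequence. We extend this theorem in two directions.
On an orientable surface of any genus, we prove that the weights along
every line in homology form a real-rooted polynomial, and that their
Toeplitz minors of order two have nonnegative coefficients.
On the torus, we form the Toeplitz determinants of any order whose
entries are the rows of the Newton polygon. We prove that the
coefficients of each determinant are again a coefficientwise P\'olya
frequency sequence, and satisfy the stronger elementary positivity.
The first proof is a localization argument for height functions.
The second constructs positive bases in tensor products of
rectangular evaluation modules.
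\end{abstract}

\section{Introduction}

Two perfect matchings of a bipartite graph differ by an integral
cycle. When the graph lies on a surface, this sorts the matchings
into homology classes, and one can ask which inequalities the weights
of the classes must satisfy.

On a cylinder the weights form a single sequence. Saldanha and Tomei
showed that its generating polynomial is real-rooted for quadriculated
annuli \cite{ST}. For nonnegative coefficients, real-rootedness is
equivalent to nonnegativity of all Toeplitz minors \cite{ASW}.
Pylyavskyy proved much more: for every cylindrical graph, these minors
have nonnegative coefficients in the edge weights
\cite[Theorem~1.1]{Pyl}. He also conjectured a stronger elementary
positivity, and showed it to be equivalent to Stembridge's conjecture
on monomial characters \cite{Stem}.

On a torus the weights fill a polygon. Up to signs they are the
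coefficients of a Harnack curve \cite{KOS}. Kornev recently proved
that these coefficients are real-rooted along every lattice line
\cite{Kor}, and coefficientwise nonnegativity of the Toeplitz minors
along a line was then obtained in \cite{Toric}. These are the closest
earlier results known to us.

Two questions remain after this work. The first is whether anything
survives in higher genus, where the weights are no longer the
coefficients of one Kasteleyn determinant. The second is how different
lines on the torus are related, since the theorems above treat one
line at a time. We address both.

\subsection{Surfaces of any genus}

Let $\Sigma$ be a compact connected orientable surface, possibly with
boundary. Let $G$ be a finite bipartite graph embedded in $\Sigma$,
with parallel edges allowed, and fix a perfect matching $M_0$.
Orient all edges from black to white, so that $M-M_0$ is a cycle for
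each perfect matching $M$. For $\alpha\in H_1(\Sigma;\ZZ)$, put
\[
a_\alpha=\sum_{[M-M_0]=\alpha}\ \prod_{e\in M}y_e .
\]
A class $\alpha$ and a nonzero class $v$ determine the
\emph{line polynomial}
\[
A(x)=\sum_{l\in\ZZ}a_{\alpha+lv}\,x^l .
\]

Let $e_1,\ldots,e_r$ be the elementary symmetric polynomials in
$x_1,\ldots,x_r$. We call a Laurent polynomial $B(x)=\sum b_lx^l$
over $\ZZ[\yy]$ \emph{elementary positive in $r$ colors} if
\[
B(x_1)\cdots B(x_r)\in\NN[\yy][e_1,\ldots,e_{r-1},e_r^{\pm1}].
\]
Products of the $e_i$ are Schur positive. Hence this property implies
that all $r\times r$ minors of $(b_{q-p})_{p,q}$ have nonnegative
coefficients; see \cite[Lemma~2.1]{Pyl} and its proof. If all minors
have nonnegative coefficients, $(b_l)$ is \emph{coefficientwise
P\'olya frequency}.

\begin{theorem}\label{thm:surface}
Let $A\ne0$ be a line polynomial of a bipartite graph on an orientable
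surface.
\begin{enumerate}
\item For positive edge weights, every zero of $A$ in
$\mathbb C\setminus\{0\}$ is real and negative. Equivalently, all
Toeplitz minors of $(a_{\alpha+lv})_l$ are nonnegative.
\item The polynomial $A$ is elementary positive in two colors.
In particular, its $2\times2$ Toeplitz minors have nonnegative
coefficients.
\end{enumerate}
\end{theorem}

Orientability is needed: a cycle parallel to the boundary of a
M\"obius band gives $1+x^2$.

\begin{example}\label{ex:pants}
On a pair of pants, draw disjoint even cycles around two of the holes.
Let $\mathbf p$ and $\mathbf q$ list the alternating weight ratios of
the cycles in the two families. Up to a monomial, the diagonal line
polynomial is $\sum_le_l(\mathbf p)e_l(\mathbf q)x^l$. This case of
Theorem~\ref{thm:surface} is Mal\'o's theorem that Hadamard products
preserve the property of having only negative roots \cite{Malo}.
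\end{example}

\subsection{The torus theorem}

Now let $\Sigma$ be a torus. Choose any basis $u,v$ of its homology
and any class $\alpha$. The \emph{rows} of the Newton polygon are
\[
A_d(x)=\sum_la_{\alpha+du+lv}\,x^l,\qquad d\in\ZZ .
\]
For $j\ge1$, form their Toeplitz determinant
\begin{equation}\label{eq:Delta}
\Delta_j(x)=\det\Bigl(A_{q-p}\bigl((-1)^{q-p}x\bigr)\Bigr)_{p,q=1}^j .
\end{equation}
Thus $\Delta_1=A_0$ and $\Delta_2=A_0(x)^2-A_1(-x)A_{-1}(-x)$.
In general $\Delta_j$ is a signed expression in $2j-1$ consecutive rows.

\begin{theorem}\label{thm:torus}
For every bipartite graph on a torus and all $j,r\ge1$, the polynomial
$\Delta_j$ is elementary positive in $r$ colors. In particular, its
coefficients form a coefficientwise P\'olya frequency sequence, and it
is real-rooted or zero for positive edge weights.
\end{theorem}

The case $j=1$ contains \cite[Theorem~1.1]{Toric} and, since a cylinder
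embeds in a torus, \cite[Theorem~1.1]{Pyl}. By
\cite[Theorem~1.5]{Pyl}, it also contains Stembridge's interval-product
conjecture, whose four-column and two-row cases appear in
\cite{Pyl,MN}. The cases $j\ge2$ give inequalities between different
rows: one may take a Toeplitz determinant in one lattice direction,
and then any Toeplitz minor of the result in the other.

\begin{example}\label{ex:honeycomb}
At unit weights, the $3\times3$ honeycomb on the torus has rows
\[
A_{-1}=1,\qquad A_0=3+3x,\qquad A_1=3+21x+3x^2,\qquad A_2=(1+x)^3 .
\]
They give
\[
\Delta_2=6+39x+6x^2,\qquad \Delta_3=(1+x)(10+182x+10x^2).
\]
The theorem does not extend to nonconsecutive minors of the matrix in
\eqref{eq:Delta}. For instance,
\[
A_0(x)A_1(-x)-A_{-1}(-x)A_2(x)=(1+x)(8-65x+8x^2)
\]
has roots of both signs.
\end{example}

We do not prove coefficientwise positivity of all orders on an
arbitrary surface. That statement is left as
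Conjecture~\ref{conj:all}.

\subsection{Guide to the proofs}

Section~\ref{sec:heights} proves Theorem~\ref{thm:surface}. It is
elementary and independent of the later sections.
Section~\ref{sec:seeds} collects what we need about theta functions,
from Gross--Hacking--Keel--Kontsevich \cite{GHKK} and
Burcroff--Lee--Mou \cite{BLM}. Section~\ref{sec:basis} combines this
with a theorem of M\'esz\'aros, Musiker, Sherman-Bennett, and Vidinas
\cite{MMSV} to construct a positive basis of a tensor product.
Section~\ref{sec:traces} writes $\prod_a\Delta_j(x_a)$ as a trace on
that tensor product and proves Theorem~\ref{thm:torus}.

\section{Height functions}\label{sec:heights}

We will bound a characteristic function away from zero by showing
that it is smallest for a sum of independent Bernoulli variables.
The method is modeled on the localization arguments of
Lov\'asz--Simonovits \cite{LS} and Eldan \cite{Eldan}. In particular,
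the idea of localizing in a direction that leaves a test function
unchanged appears in the work of Eldan, Koehler, and Zeitouni
\cite{EKZ}.

\subsection{A compact class of measures}

Let $F$ be a finite set. A \emph{height function} is a map
$h:F\times\ZZ\to\RR$ such that
\[
T(h)=h(a,n+1)-h(a,n)
\]
does not depend on $(a,n)$. Let $\cH$ be the space of height functions
modulo constants. A \emph{root} is a linear form $h\mapsto h(p')-h(p)$
with $p,p'\in F\times\ZZ$. In particular, $T$ is a root.

Fix a finite set $\cE$ of roots that spans $\cH^*$, and call its
elements \emph{edges}. Assign to each edge a set consisting of one
integer or two consecutive integers. Let $\Omega$ be the set of
integer-valued height functions on which every edge takes an assigned
value. This set is finite, and we assume it is nonempty.

\begin{proposition}\label{prop:heights}
For every real linear form $\beta$ on $\cH$, the sum
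$\sum_{h\in\Omega}e^{\beta(h)}x^{T(h)}$ has no zeros outside
$(-\infty,0]$.
\end{proposition}

We first enlarge the family of weights. The set
\[
\mathcal K=\{g\in\cH:\ T(g)=1,\
|\varepsilon(g)|\le1\text{ for all }\varepsilon\in\cE\}
\]
is compact. Let $\cR$ consist of the roots $h(a,n)-h(b,0)$ with
$|n|\le n_0$. We choose $n_0$ so large that $\cR$ contains $T$,
$\varepsilon$, and $\varepsilon\pm T$ for each edge $\varepsilon$,
and that $n_0>1+|g(a,0)-g(b,0)|$ throughout $\mathcal K$.
Then $\cR=-\cR$, and for each $g\in\mathcal K$ and each root $\rho$,
\begin{equation}\label{eq:roots}
|\rho(g)|\le1\ \Longrightarrow\ \rho\in\cR,\qquad\qquad
\rho\in\cR,\ \rho(g)\ge1\ \Longrightarrow\ \rho-T\in\cR .
\end{equation}

We identify a nonzero measure on $\Omega$ with its normalization.
Let $\cP$ be the closure, in the probability simplex, of the measures
\begin{equation}\label{eq:gibbs}
\exp\Bigl(\beta-\sum_{\rho\in\cR}t_\rho\rho^2\Bigr),
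\qquad\beta\in\cH^*,\quad t_\rho\ge0 .
\end{equation}
The class $\cP$ is compact and is preserved by multiplication by any
function \eqref{eq:gibbs}.

Call $\rho\in\cR$ \emph{active} for $\mu\in\cP$ if
$\mu e^{s\rho^2}\in\cP$ for all small $s>0$. Every edge is active,
since $\varepsilon^2$ is an affine function of $\varepsilon$ on
$\Omega$. Moreover,
\begin{equation}\label{eq:active}
\mu\text{ is a limit of measures \eqref{eq:gibbs} with }t_\rho=0
\text{ for every inactive }\rho .
\end{equation}
To see this, take a sequence converging to $\mu$ along which each
$t_\rho$ converges in $[0,\infty]$. If the limit of $t_\rho$ is
positive, then $\rho$ is active. If it is zero, replacing $t_\rho$ by
zero does not change the limiting measure.

The next lemma uses a standard rounding from discrete convex analysis
\cite{Murota}.

\begin{lemma}[No gaps]\label{lem:gaps}
For $\mu\in\cP$, the values of $T$ on the support of $\mu$ form an
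interval of integers.
\end{lemma}

\begin{proof}
Let $h,h'$ lie in the support, with $d=T(h')-T(h)\ge2$. Set
\[
h_c=h+\Bigl\lfloor\frac{h'-h+c}{d}\Bigr\rfloor,\qquad0\le c<d .
\]
Then $T(h_c)=T(h)+1$ and $\sum_ch_c=(d-1)h+h'$. For every root $\rho$,
the number $\rho(h_c)$ is the floor or the ceiling of
$((d-1)\rho(h)+\rho(h'))/d$. It follows that $h_c\in\Omega$ and
\[
\sum_c\rho(h_c)^2\le(d-1)\rho(h)^2+\rho(h')^2 .
\]
Therefore $\prod_c\mu(h_c)\ge\mu(h)^{d-1}\mu(h')$. This holds for the
measures \eqref{eq:gibbs} and passes to their limits. So each $h_c$
lies in the support.
\end{proof}

\subsection{The minimizers}

Fix $\theta\in[0,\pi)$ and write $Z(\mu)=\mu[e^{i\theta T}]$, where
brackets denote expectation. In this subsection we assume that $Z$
does not vanish on $\cP$. Fix $\eta>0$ and let $\mu\in\cP$ minimize
\begin{equation}\label{eq:objective}
|Z(\mu)|-\eta\|\mu\|^2,\qquad
\|\mu\|^2=\sum_{h\in\Omega}\mu(h)^2 .
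\end{equation}
Define $g\in\cH$ by
\[
\ell(g)=\operatorname{Im}\frac{\mu[\ell\,e^{i\theta T}]}{Z(\mu)}
\qquad\text{for all }\ell\in\cH^* .
\]
We write $\ell\equiv\ell'$ if $\ell-\ell'$ is constant on the support
of $\mu$.

\begin{lemma}[Splitting]\label{lem:split}
\begin{enumerate}
\item If $\rho\in\cR$ and $\rho(g)=0$, then $\rho\equiv0$.
\item Let $\rho$ be active, and let $\rho'$ and $\rho-\rho'$ lie in
$\cR$. If $\rho'(g)=\lambda\rho(g)$ with $0\le\lambda\le1$, then
$\rho'\equiv\lambda\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\ell_0=\rho$ in the first case and $\ell_0=\rho'-\lambda\rho$ in
the second. Let $\ell=\ell_0-\mu[\ell_0]$. In the second case,
\[
\ell_0^2=(1-\lambda)\rho'^2+\lambda(\rho-\rho')^2
-\lambda(1-\lambda)\rho^2 ,
\]
and the only negative coefficient belongs to an active root. In both
cases, therefore, the measures
\[
\mu_\pm\ \propto\ \mu\exp(\pm s\ell-s^2\ell^2/2)
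\]
lie in $\cP$ for small $s$. The terms of order $s^2$ in the exponential
cancel, so after normalization $\mu_\pm=\mu(1\pm s\ell)+O(s^3)$.

Since $\ell_0(g)=0$, the number $c=\mu[\ell e^{i\theta T}]/Z(\mu)$ is
real. We have $Z(\mu_\pm)=Z(\mu)(1\pm sc)+O(s^3)$, and hence
\begin{align*}
|Z(\mu_+)|+|Z(\mu_-)|&=2|Z(\mu)|+O(s^3),\\
\|\mu_+\|^2+\|\mu_-\|^2&=2\|\mu\|^2+2s^2\|\ell\mu\|^2+O(s^3).
\end{align*}
Minimality of \eqref{eq:objective} forces $\ell\mu=0$.
\end{proof}

\begin{lemma}\label{lem:bernoulli}
Under $\mu$, the variable $T$ is a constant plus a sum of at most $|F|$
independent Bernoulli variables.
\end{lemma}

\begin{proof}
If $T$ takes at most two values on the support, apply
Lemma~\ref{lem:gaps}. Assume from now on that it takes at least three.
Then $T(g)\ne0$ by Lemma~\ref{lem:split}(1). That lemma is unaffected
by multiplying $g$ by a nonzero real number, so we may assume $T(g)=1$.

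We first show that every active root satisfies $|\rho(g)|<1$.
Suppose an edge satisfies $\varepsilon(g)>1$, after a change of sign if
necessary. Lemma~\ref{lem:split}(2) gives
$T\equiv\varepsilon/\varepsilon(g)$, which takes at most two values.
This is excluded, so $g\in\mathcal K$. Next, if $T$ were active, the
same lemma would give $\varepsilon\equiv\varepsilon(g)T$ for every
edge. Some edge has $\varepsilon(g)\ne0$, so this is also excluded.
Finally, suppose an active root has $\rho(g)\ge1$. By \eqref{eq:roots}
and the lemma, $T\equiv\rho/\rho(g)$. This makes $T$ active, a
contradiction.

The values of $g$ form a subset of $\RR$ invariant under integer
shifts. It has $n\le|F|$ gaps in each period. For each gap choose a
root $\delta_i=h(p')-h(p)$ such that $g(p)<g(p')$ are its endpoints.
Points with equal values of $g$ have constant height difference on the
support, by Lemma~\ref{lem:split}(1) and \eqref{eq:roots}. Hence
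\[
T\equiv\delta_1+\cdots+\delta_n .
\]
Say that a root $h(p')-h(p)$ \emph{covers} the open interval between
$g(p)$ and $g(p')$, together with its integer translates. If an active
root $\rho$ covers the $i$th gap, apply Lemma~\ref{lem:split}(2) at
both ends of that gap. The roots involved lie in $\cR$ by
\eqref{eq:roots}, and subtraction gives
\begin{equation}\label{eq:proportional}
\delta_i/\delta_i(g)\equiv\rho/\rho(g).
\end{equation}
Every gap is covered by an edge. Otherwise, the height function that
rises by one across each translate of this gap, and nowhere else, would
be a nonzero element of $\cH$ killed by all edges.

Call a value of $g$ a \emph{cut} if no active root covers it. The cuts
divide the $n$ gaps, taken in cyclic order, into blocks; with no cuts
there is one block. By \eqref{eq:proportional}, the variables
$\delta_i/\delta_i(g)$ in a block agree up to constants and take at
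most two values. Thus the sum $D_B$ of the $\delta_i$ in a block $B$
takes at most two values.

The $D_B$ are independent. To prove this, condition the measures in
\eqref{eq:active} on the event that points with equal values of $g$
have the height differences they have under $\mu$. This event has
$\mu$-probability one, so the conditioned measures still converge to
$\mu$. Integer height functions with these differences are parametrized
by $(\delta_1,\ldots,\delta_n)\in\ZZ^n$. In these coordinates each
active root, and in particular each edge, involves a single block.
The blocks are therefore independent under the conditioned measures,
and hence under $\mu$.

It remains to see that the values of $D_B$ are consecutive. Multiply
$\mu$ by $\exp(-s\sum_{B'\ne B}D_{B'})$ and let $s\to\infty$.
The limit lies in $\cP$, and under it $T$ has the law of $D_B$ plus a
constant. Now apply Lemma~\ref{lem:gaps}.
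\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:heights}]
Call $\theta\in[0,\pi)$ good if $\nu[e^{i\theta T}]\ne0$ for all
$\nu\in\cP$. Zero is good, and the good set is open because $\cP$ is
compact. For $0\le p\le1$ we have
$|1-p+pe^{i\theta}|\ge\cos(\theta/2)$. So at a good angle,
Lemma~\ref{lem:bernoulli} and minimality of \eqref{eq:objective} give
\[
\bigl|\nu[e^{i\theta T}]\bigr|\ge\cos(\theta/2)^{|F|}-\eta
\qquad\text{for all }\nu\in\cP .
\]
Letting $\eta\to0$ shows that the good set is also closed in $[0,\pi)$.
Hence every angle is good. Take $\nu\propto e^{\beta+cT}$ with
$c\in\RR$ to exclude a zero at $x=e^{c+i\theta}$, and use complex
conjugation for negative angles.
\end{proof}

\subsection{From heights to matchings}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
A surface with boundary is a retract of its double, so its homology
injects into that of the double. We may therefore assume that $\Sigma$
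is closed. After changing $M_0$ and multiplying $A$ by a power of $x$,
we may also assume $\alpha=0$.

Add vertices and edges to extend $G$ to a cell decomposition of
$\Sigma$. Let $F$ be its set of faces, oriented by $\Sigma$, and let
$C$ be a cellular cycle representing $v$. The cycles in the class $lv$
are the chains $lC+\partial h$, where $h\in\ZZ^F$ is unique up to a
constant. Extend $h$ to $F\times\ZZ$ by $h(a,n)=h(a)+nl$, so that
$T(h)=l$. If an edge $e$ has the face $a$ on its left and $b$ on its
right, its coefficient in $lC+\partial h$ is the root
\[
\varepsilon_e=h(a,C_e)-h(b,0).
\]
These roots span $\cH^*$, since $v$ is nonzero in real homology.

The chain $M_0+lC+\partial h$ is a perfect matching of $G$ exactly when
its coefficients lie in $\{0,1\}$ on the edges of $G$ and vanish on the
added edges. Its weight is then a constant times $e^{\beta(h)}$, where
$\beta=\sum_{e\in G}\varepsilon_e\log y_e$.
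Proposition~\ref{prop:heights} proves (1).

For (2), fix a monomial in $\yy$ occurring in $A(x_1)A(x_2)$. Its edges
form a spanning subgraph $G'$ consisting of disjoint even cycles and
isolated edges. The pairs of matchings with this weight are the pairs
$(M,M')$, where $M$ is a perfect matching of $G'$ and $M'$ is obtained
by switching all cycles. Their classes have a fixed sum $sv$. The
coefficient of our monomial is therefore $\sum_lN_lx_1^lx_2^{s-l}$,
where $\sum_lN_lx^l$ is the line polynomial of $G'$ at unit weights and
$N_l=N_{s-l}$. By (1), this coefficient is a positive constant times a
power of $e_2$ and a product of factors $e_1$ and
\[
(x_1+cx_2)(x_1+c^{-1}x_2)=e_1^2+(c+c^{-1}-2)e_2,\qquad c>0 .
\]
Its coefficients in $e_1,e_2$ are thus nonnegative. They are integers
because the $N_l$ are integers.
\end{proof}

\section{Seeds and theta functions}\label{sec:seeds}

We now prepare the proof of Theorem~\ref{thm:torus}. Fix $r$, and
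abbreviate $\NN[x_1,\ldots,x_r]$ and $\NN[e_1,\ldots,e_r]$ to
$\NN[\xx]$ and $\NN[\ee]$. Let $S$ be one of these two semirings.

\subsection{The positivity theorem}

A \emph{seed} consists of a lattice $L$, a finite set $I$, and, for
each $i\in I$, a vector $b_i\in L$, a linear form $\gamma_i:L\to\ZZ$,
and an \emph{exchange polynomial} $E_i\in1+XS[X]$. We require that the
matrix $(\gamma_i(b_{i'}))$ be skew-symmetric and that the $b_i$ lie in
an open half-space. Exchange polynomials of higher degree were
introduced by Chekhov and Shapiro \cite{CS}.

Write $t^m$ for the monomial with exponent $m\in L$, and put
$X_i=t^{b_i}$ and $b(d)=\sum d_ib_i$. We use series supported on
finitely many translates of $b(\NN^I)$. Let $\mathfrak g$ be the
completed Lie algebra over $\QQ[\xx]$ with basis $\xi_d$, for
$d\in\NN^I\setminus\{0\}$, whose bracket and action by derivations are
\[
[\xi_d,\xi_{d'}]=\bigl(d\cdot\gamma(b(d'))\bigr)\xi_{d+d'},\qquad
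\xi_d(t^m)=\bigl(d\cdot\gamma(m)\bigr)t^{m+b(d)} .
\]
For $\sigma\in\RR^I$, each $\mathsf g\in\exp\mathfrak g$ factors
uniquely as $\mathsf g_+^\sigma\mathsf g_0^\sigma\mathsf g_-^\sigma$,
where the factors involve the $\xi_d$ with $\sigma\cdot d$ positive,
zero, and negative, respectively. There is a unique $\mathsf g$ such
that, for every $d$,
\begin{equation}\label{eq:initial}
[\xi_d]\log\mathsf g_0^{\gamma(b(d))}=
\begin{cases}
\frac1n[X^n]\log E_i&\text{if $d$ is $n$ times the $i$th unit vector},\\
0&\text{otherwise}.
\end{cases}
\end{equation}
This is the Kontsevich--Soibelman description of the consistent
scattering diagram with initial walls $E_i(X_i)$; see \cite{KS} and
\cite[Theorems~1.17 and~1.21]{GHKK}. Call $\sigma$ \emph{generic} if
no $\sigma\cdot d$ vanishes. Then $\fp_\sigma=\mathsf g_-^\sigma$ is
the wall-crossing automorphism from the positive orthant to $\sigma$.
A series $f$ is \emph{positive over $S$} if $\fp_\sigma f$ has
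coefficients in $S$ for all generic $\sigma$. Such a series itself has
coefficients in $S$, and products of positive series are positive.

We quote the following facts. They are stated in the references for
linearly independent exponents, which can be arranged by adding
principal coefficients. Our version follows by specialization.

\begin{theorem}[\cite{GHKK,BLM}]\label{thm:theta}
For each $m\in L$ there is a \emph{theta function} $\vartheta_m$, equal
to $t^m$ plus terms $t^{m+b(d)}$ with $d\ne0$, with these properties.
\begin{enumerate}
\item Each $\vartheta_m$ is positive over $S$.
\item In the unique expansion $f=\sum c_m\vartheta_m$ of a series, $c_m$
is the coefficient of $t^m$ in $\fp_\sigma f$ for generic $\sigma$
sufficiently close to $\gamma(m)$. In particular, if $f$ is positive
over $S$, then every $c_m$ lies in $S$.
\item If all $E_i$ have degree one, every cluster variable is a theta
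function.
\end{enumerate}
\end{theorem}

Theta functions are the sums over broken lines of
\cite[Section~3]{GHKK}. Part (2) is in the proof of
\cite[Proposition~6.4]{GHKK}, and (3) is \cite[Theorem~4.9]{GHKK}.
Part (1) rests on the theorem of Burcroff, Lee, and Mou that the
coefficients of every wall function are polynomials over $\NN$ in the
coefficients of the $E_i$ \cite[Sections~1.2--1.3]{BLM}. This is the
source of elementary positivity in our proof.

\subsection{Freezing and folding}

To \emph{freeze} an index is to delete it from $I$. An
\emph{$X_i$-string} of a series is the sum of its terms with exponents
in one coset of $\ZZ b_i$. The form $\gamma_i$ is constant on each such
string.

\begin{lemma}[Freezing]\label{lem:freeze}
\begin{enumerate}
\item A positive series stays positive when an index $i$ is frozen.
\item If the $b_i$ are linearly independent, freezing $i$ changes
$\vartheta_m$ by deleting the terms $t^{m+b(d)}$ with $d_i>0$.
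\item In a positive Laurent polynomial, each $X_i$-string with
$\gamma_i<0$ is divisible by $E_i(X_i)^{-\gamma_i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Setting $\xi_d=0$ for $d_i>0$ is a Lie algebra homomorphism. It respects
the factorizations and \eqref{eq:initial}. It therefore sends
$\fp_\sigma$ to the automorphism $\fp_{\sigma'}$ of the frozen seed,
where $\sigma'$ omits $\sigma_i$. Together with
Theorem~\ref{thm:theta}(2), this proves (2). To any fixed order,
$\fp_\sigma$ involves no $d$ with $d_i>0$ once $\sigma_i$ is large.
It then equals $\fp_{\sigma'}$, which proves (1).

For (3), freeze all indices except $i$. For $\sigma_i<0$ we get
$\fp_\sigma t^m=t^mE_i(X_i)^{\gamma_i(m)}$. So the quotient of the
string by $E_i(X_i)^{-\gamma_i}$ has coefficients in $S$. Multiplying
back produces no cancellation, so the quotient is finite.
\end{proof}

Suppose that indices $0_1,\ldots,0_r$ have the same vector $b_0$.
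By skew-symmetry, the sublattice $L'$ on which their forms
$\gamma_{0_a}$ agree contains every $b_i$. The \emph{folded} seed lives
on $L'$. In it, these indices are replaced by one index $0$ with
exchange polynomial $\prod_aE_{0_a}$.

\begin{lemma}[Folding]\label{lem:fold}
A positive series supported on $L'$ is positive for the folded seed.
\end{lemma}

\begin{proof}
Let $\pi$ add the coordinates $0_1,\ldots,0_r$ of $d$. The map
$\xi_d\mapsto\xi_{\pi(d)}$ is a Lie algebra homomorphism compatible with
the action on series supported on $L'$. It takes the factorization at
$\sigma\circ\pi$ to the factorization at $\sigma$. For every $d$, the
point $\gamma(b(d))$ is the pullback of the corresponding point for
$\pi(d)$. Summing \eqref{eq:initial} over each fiber of $\pi$ shows that
$\mathsf g$ maps to the element attached to the folded seed. So the
folded $\fp_\sigma$ acts as $\fp_{\sigma\circ\pi}$, and
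$\sigma\circ\pi$ is generic whenever $\sigma$ is.
\end{proof}

\section{A positive basis}\label{sec:basis}

\subsection{Particles on a ring}

Let $N=2k$ with $k\ge2$, and work over $K=\QQ(x_1,\ldots,x_r)$.
With $\mathsf E_{pq}$ denoting matrix units, put
\[
F_i=\mathsf E_{i+1,i}\quad(1\le i<N),\qquad
F_N=(-1)^{k-1}z\,\mathsf E_{1,N}.
\]
These matrices generate the Lie algebra $\fn\subset\mathfrak{sl}_N[z]$
of matrices that are strictly lower triangular at $z=0$.

The space $V=\bigwedge^kK^N$ has a standard basis $|J\rangle$ indexed by
$k$-subsets. We view $J$ as a configuration of particles on a ring of
$N$ sites. Then $F_i$ makes a particle \emph{hop} from site $i$ to an
empty site $i+1$. The coefficient is $z$ for $i=N$ and $1$ otherwise.

Let $V_j\subset V^{\otimes j}$ be the irreducible $GL_N$-module with
character $s_{(j^k)}$. Write $V_j(x)$ for the $\fn$-module obtained by
setting $z=x$, and let
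\[
\VV=V_j(x_1)\otimes\cdots\otimes V_j(x_r).
\]

\begin{theorem}\label{thm:basis}
The module $\VV$ has a basis of weight vectors in which every
$F_i^c/c!$ has entries in $\NN[\ee]$.
\end{theorem}

We will realize $\VV^*$ as a space of power series. A \emph{box} is a
pair $(i,s)$ with $i\in\ZZ/N$, $s\ge1$, and $i\equiv s\pmod2$. We call
$s$ its \emph{layer}. Give each box a variable $t_{i,s}$ and set
\[
\Gamma=\cdots\Gamma_3\Gamma_2\Gamma_1,\qquad
\Gamma_s=\prod_{i\equiv s}\exp(t_{i,s}F_i).
\]
Let $J_0$ be the set of odd sites, and define $p_J(z)$ by
$\Gamma|J_0\rangle=\sum_Jp_J(z)|J\rangle$. The terms of $p_J$ are the
\emph{histories} of hops leading from $J_0$ to $J$. For a series $f$, let
$f^{(n)}$ be obtained by setting $t_{i,s}=0$ for $s>n$.

Let $\vv=|J_0\rangle^{\otimes rj}\in\VV$. Since the $x_a$ are distinct
and nonzero, evaluation maps $\fn$ onto $\mathfrak{sl}_N^{\oplus r}$.
Hence $\vv$ generates $\VV$, and
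\[
\varphi\longmapsto\varphi(\Gamma\vv)
\]
identifies $\VV^*$ with the span $W$ of the products
\begin{equation}\label{eq:products}
P=\prod_{a=1}^r\prod_{c=1}^jp_{J_{a,c}}(x_a).
\end{equation}
Our goal is to show that $W$ has a basis of theta functions.

\subsection{The two seeds}

For $n\ge2$, take the lattice of Laurent monomials in the $t_{i,s}$
with $s\le n$ and in auxiliary variables $u_1,\ldots,u_r$.
The seed $\tilde\sd_n$ has one index for each box with $s\le n-2$.
Its exchange polynomial is $1+X$, and
\[
X_{i,s}=\frac{t_{i,s+2}}{t_{i,s}},\qquad
\gamma_{i,s}(m)=m_{i-1,s+1}+m_{i+1,s+1}-m_{i,s}-m_{i,s+2}.
\]
There are $r$ further indices $0_a$, with exchange polynomials
$1+x_aX$ and with
\[
X_{0_a}=X_0=\prod_{s\le2}t_{i,s},\qquad
\gamma_{0_a}=\kappa-\deg_{u_a},\qquad
\kappa(m)=\sum_im_{i,1}-\sum_im_{i,2}.
\]
Skew-symmetry is a direct check, and the form $\sum s\,m_{i,s}$ is
positive on the exponents of $X_0$ and of every $X_{i,s}$.

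Let $\sd_n$ be the folded seed. Its monomials involve the $u_a$ only
through $u=u_1\cdots u_r$, and its exchange polynomial at $0$ is
\[
E(X)=\prod_a(1+x_aX)=1+e_1X+\cdots+e_rX^r .
\]
Its theta functions are therefore positive over $\NN[\ee]$.

We use the following description of planar dimers. The height of a
matching $M$ is the $2$-chain bounded by its difference with the
minimal matching, normalized to vanish on the outer face.

\begin{theorem}[{\cite[Section~6]{MMSV}}]\label{thm:mmsv}
Let $H$ be a connected plane bipartite graph in which every edge lies
in a perfect matching, and which has a bounded face. Take the cluster
algebra of its dual quiver, with initial variables $\mathsf A_f$ and
principal coefficients $\mathsf y_f$ indexed by bounded faces. Then
\[
\sum_M\ \prod_f\mathsf y_f^{\,\operatorname{ht}(M)_f}
\mathsf A_f^{\,|\partial f|/2-1-|M\cap\partial f|}
\]
is a cluster variable.
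\end{theorem}

\begin{lemma}\label{lem:plucker}
For all $J$, $a$, and $n\ge2$, the polynomial $u_ap_J^{(n)}(x_a)$ is
positive over $\NN[\xx]$ for $\tilde\sd_n$.
\end{lemma}

\begin{proof}
First let $n$ be even and $J=J_0$. Let $H$ have vertex set
$\ZZ/N\times\{1,\ldots,n\}$. Join $(i,s)$ to $(i,s+1)$ for $s<n$, and
join $(i,s)$ to $(i+1,s)$ when $(i,s)$ is a box. Draw $H$ in the plane
with the first layer innermost. Its bounded faces are a central
$2N$-gon and one hexagon between the edges of the boxes $(i,s)$ and
$(i,s+2)$, for each $s\le n-2$.

Histories from $J_0$ to $J_0$ correspond to perfect matchings of $H$.
The edge of a box is used when that hop occurs. For $i\equiv s$, the
edge from $(i,s)$ to $(i,s+1)$ is used when site $i$ is occupied after
step $s$. For $i\not\equiv s$, it is used when the site is empty.
Every edge is used by some history. Indeed, it suffices to take no
hops, all hops, and the histories with one hop in layer $1$ followed by
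the other $N-1$ hops in the last two layers.

Let $m$ be a history with $l$ hops from each site. Relative to the empty
history, its height is $l$ on the central face and
$h_{i,s}=\sum_{s'>s}m_{i,s'}$ on the hexagon $(i,s)$. So, for one of the
two vertex colorings, the empty history is minimal. The term of
$p_{J_0}(x_a)$ indexed by $m$ is $(x_aX_0)^l\prod X_{i,s}^{h_{i,s}}$.
The matching contains $2-\gamma_{i,s}(m)$ edges of the hexagon $(i,s)$
and $N-\kappa(m)$ edges of the central face. Thus the exponents of the
$\mathsf A_f$ in Theorem~\ref{thm:mmsv} are the values of $\gamma_{i,s}$
and $\gamma_{0_a}$ on $u_at^m$.

It follows that $u_ap_{J_0}^{(n)}(x_a)$ is a cluster variable when the
other indices $0_{a'}$ are omitted. On its terms we have
$\gamma_{0_{a'}}=\kappa\ge0$, with equality for the empty history.
By the separation formula \cite[Corollary~6.3]{FZ}, the same mutation
sequence produces it in $\tilde\sd_n$, with no extra monomial factor.
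It is positive by Theorem~\ref{thm:theta}.

For general $J$ and $n$, choose an even $n'>n$ and a sequence of hops
from $J$ to $J_0$ in layers $n+1,\ldots,n'$. The coefficient of the
corresponding monomial in $p_{J_0}^{(n')}(x_a)$ is $p_J^{(n)}(x_a)$
times a power of $x_a$. Freeze the indices of $\tilde\sd_{n'}$ that do
not belong to $\tilde\sd_n$. The automorphisms $\fp_\sigma$ then neither
change nor involve the variables in layers above $n$. Hence this
coefficient is positive, by Lemma~\ref{lem:freeze}(1).
\end{proof}

Let $P$ be a product \eqref{eq:products}. By Lemmas~\ref{lem:plucker}
and~\ref{lem:fold}, $u^jP^{(n)}$ is positive over $\NN[\xx]$ for
$\sd_n$. Write the theta function of $\sd_n$ with leading term $u^jt^m$
as $u^j\Theta_m^{(n)}$. Then
\begin{equation}\label{eq:expansion}
P^{(n)}=\sum_mc_m(P)\,\Theta_m^{(n)},\qquad c_m(P)\in\NN[\xx].
\end{equation}
There is no cancellation in this sum. So it is finite, and every
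monomial of a $\Theta_m^{(n)}$ appearing in it is a monomial of $P$.

Set the variables of layer $n+1$ to zero in the expansion of
$P^{(n+1)}$. By Lemma~\ref{lem:freeze}(2), this sends
$\Theta_m^{(n+1)}$ to $\Theta_m^{(n)}$ if $m$ vanishes in that layer,
and to zero otherwise. Thus $c_m(P)$ does not depend on $n$, once $n$
reaches the last layer of $m$. Let $\mathcal B$ be the set of $m$ with
$c_m(P)\ne0$ for some $P$. For $m\in\mathcal B$, the polynomials
$\Theta_m^{(n)}$ are the truncations of one power series $\Theta_m$.
These series are linearly independent.

\subsection{Identifying the span}

We prove that $\Theta_m\in W$ in two steps. Divisibility at the
hexagons makes $\Theta_m$ a matrix coefficient of a larger module.
Divisibility at the central face then reduces that module to $\VV$.

Put $Q=rj$ and $\mathcal V=V^{\otimes Q}\otimes K[z_1,\ldots,z_Q]$.
Let $\fn$ act on $\mathcal V$ with $z=z_b$ in the $b$th factor, and let
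$\ww=|J_0\rangle^{\otimes Q}$. The products in the next proof are the
standard monomials of the quantum Grassmannian; compare \cite{SS}.

\begin{lemma}[The hexagons]\label{lem:hexagons}
For $m\in\mathcal B$, there is a $K$-linear form $\varphi$ on
$\mathcal V$ with $\Theta_m=\varphi(\Gamma\ww)$.
\end{lemma}

\begin{proof}
Call a homogeneous series in the $t_{i,s}$ \emph{admissible} if
\begin{enumerate}
\item[(a)] each of its exponents $\nu$ satisfies
$\nu_{i\pm1,2}\le\nu_{i,1}\le Q$;
\item[(b)] each $X_{i,s}$-string with $\gamma_{i,s}<0$ is divisible by
$(1+X_{i,s})^{-\gamma_{i,s}}$.
\end{enumerate}
The coordinates of $\Gamma\ww$ are the products of $Q$ series of the
form $[z^l]p_J(z)$. They are homogeneous. They satisfy (a) because a
hop in layer $2$ requires both neighboring hops in layer $1$. They
satisfy (b) by Lemmas~\ref{lem:plucker} and~\ref{lem:freeze}(3), since
(b) is preserved by products. The homogeneous components of $\Theta_m$
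are also admissible, by \eqref{eq:expansion} and
Lemma~\ref{lem:freeze}(3). It is enough to prove that the coordinates of
$\Gamma\ww$ span the admissible series in each degree.

Order the variables by layer, and order monomials lexicographically
with earlier variables larger. Let $f\ne0$ be admissible, with largest
exponent $\lambda$. We claim that every exponent $\nu$ of $f$ agreeing
with $\lambda$ in layers below $s$ satisfies
\begin{equation}\label{eq:rpp}
\nu_{i\pm1,s+1}\le\nu_{i,s}\qquad\text{for all }i\equiv s .
\end{equation}
For $s=1$ this is (a). Assume it for $s$, and let $\nu$ agree with
$\lambda$ through layer $s$. By maximality of $\lambda$, the term
$t^\nu$ is the lowest in its $X_{i,s}$-string. By (b), the string
contains a term $t^\nu X_{i,s}^c$ with $c\ge-\gamma_{i,s}(\nu)$.
Applying \eqref{eq:rpp} to that term gives
\[
\nu_{i\mp1,s+1}\le\nu_{i,s}-c
\le\nu_{i-1,s+1}+\nu_{i+1,s+1}-\nu_{i,s+2}.
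\]
So $\nu_{i,s+2}\le\nu_{i\pm1,s+1}$, which is the claim for $s+1$.

In particular $\lambda$ satisfies \eqref{eq:rpp} for every $s$, and its
entries are at most $Q$. Each set $\{\lambda\ge c\}$, for $1\le c\le Q$,
is then a history in which every site uses its earliest available
boxes. This history is the largest term of the series $[z^l]p_J$
containing it. The product of these $Q$ series has largest term
$t^\lambda$, so we can subtract a multiple of it from $f$. Only finitely
many exponents of a given degree satisfy all the inequalities
\eqref{eq:rpp}. The process therefore ends at zero.
\end{proof}

The module $M$ below is closely related to the Weyl modules of Chari
and Pressley \cite{CP}.

\begin{lemma}[The central face]\label{lem:center}
For $m\in\mathcal B$, we have $\Theta_m\in W$.
\end{lemma}

\begin{proof}
Take $\varphi$ from Lemma~\ref{lem:hexagons}. Let $U$ be the enveloping
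algebra of $\fn$, and put
\[
M=U\ww,\qquad \overline M=M/\{y\in M:\varphi(Uy)=0\}.
\]
We will show that $\overline M\cong\VV$, with $\ww$ corresponding to
$\vv$. This proves the lemma, since $\varphi$ descends to $\overline M$.

Consider the $X_0$-strings of $\Gamma_2\Gamma_1\ww$ through $1$ and
through $t_{i,1}$, for odd $i$. In one tensor factor, a history in the
first two layers has $\kappa\ge0$. Equality holds only for no hops or
for all $N$ hops. With $X=X_0$, the two strings are therefore
\[
Y_0(X)=\prod_b(1+z_bX)\,\ww,\qquad
Y_i(X)=\sum_b\prod_{b'\ne b}(1+z_{b'}X)\,F_i^{[b]}\ww,
\]
where $F_i^{[b]}$ acts in the $b$th factor and we omit the factor
$t_{i,1}$. The coefficients of $\cdots\Gamma_4\Gamma_3$ span $U$.
Thus Lemma~\ref{lem:freeze}(3), applied to $u^j\Theta_m^{(n)}$ for all
large $n$, shows that
\begin{equation}\label{eq:divisible}
E^j\mid Y_0,\qquad E^{j-1}\mid Y_i\qquad\text{in }\overline M[X].
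\end{equation}

Comparing degrees and constant terms gives $Y_0=E^j\ww$ in
$\overline M[X]$. Symmetric polynomials in the $z_b$ commute with $U$,
and they preserve $M$ because the coefficients of $Y_0$ lie in $M$.
They therefore act on $\overline M$ by evaluation at the list in which
each $x_a$ occurs $j$ times. Since $\mathcal V$ is finitely generated
over the symmetric polynomials, so is $M$. Hence $\overline M$ is
finite-dimensional.

Next, let $\psi(X)=\sum_{n\ge0}(-X)^n(z^nF_i)\ww$. We have
$Y_i=\prod_b(1+z_bX)\,\psi$, which equals $E^j\psi$ over $\overline M$.
As $\deg Y_i<rj$, the second part of \eqref{eq:divisible} says that
$E\psi$ is a polynomial of degree less than $r$. With
$\Pi(z)=\prod_a(z-x_a)$, its vanishing coefficients give
\begin{equation}\label{eq:kill}
\bigl(z^n\Pi(z)F_i\bigr)\ww=0\quad\text{in }\overline M,
\qquad i\text{ odd},\ n\ge0 .
\end{equation}

Let $\mathfrak h\subset\fn$ consist of the matrices whose value at each
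$x_a$ preserves the line through $|J_0\rangle$. It is spanned by
elements of three kinds.
\begin{itemize}
\item Elements $f(z)\mathsf E_{qp}$ with $p\ne q$ and with $p$ even or
$q$ odd. These kill $\ww$.
\item Elements $f(z)\mathsf E_{qp}$ with $p$ odd, $q$ even, and
$\Pi\mid f$. For $q=p+1$, these kill $\ww$ in $\overline M$ by
\eqref{eq:kill}. The others are commutators of these with
$\mathsf E_{q,p+1}$ if $q>p$, or with $z\mathsf E_{q,p+1}$ if $q<p$.
So they also kill $\ww$.
\item Diagonal matrices $h(z)$. If $\chi(z)$ is the sum of the odd
diagonal entries, then $h$ multiplies $\ww$ by $\sum_b\chi(z_b)$.
In $\overline M$ this is $j\sum_a\chi(x_a)$.
\end{itemize}
Thus $\mathfrak h$ acts on $\ww\in\overline M$ by the same character as
on $\vv$. The kernel of $\fn\to\mathfrak{sl}_N^{\oplus r}$ is an ideal
contained in $\mathfrak h$. It kills the generator $\ww$, and hence all
of $\overline M$. So $\overline M$ is a nonzero finite-dimensional
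$\mathfrak{sl}_N^{\oplus r}$-module. The image of $\mathfrak h$ is
parabolic, and for a Borel subalgebra inside it, $\ww$ and $\vv$ are
highest weight vectors of the same weight. Therefore
$\overline M\cong\VV$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:basis}]
By Lemma~\ref{lem:center} and linear independence, $\mathcal B$ is
finite. By \eqref{eq:expansion}, the $\Theta_m$ form a basis of $W$.
Let $\varphi_m$ be the corresponding basis of $\VV^*$. Multiplying a
monomial by $X_0$ or $X_{i,s}$ does not change its net effect on the
occupation numbers. So each $\varphi_m$ is a weight vector.

Write $\varphi_m\circ F_i^c/c!=\sum_{m'}C_{mm'}\varphi_{m'}$. Choose $n$
beyond the layers of all elements of $\mathcal B$, with
$n+1\equiv i\pmod 2$. Expand $\Theta_m^{(n+1)}$ in the variables of
layer $n+1$. The coefficient of the monomial $t_{i,n+1}^c$ is
\[
\sum_{m'}C_{mm'}\Theta_{m'}^{(n)} .
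\]
Now $u^j\Theta_m^{(n+1)}$ is positive over $\NN[\ee]$ for $\sd_{n+1}$.
After freezing, this coefficient times $u^j$ is positive over
$\NN[\ee]$ for $\sd_n$. Theorem~\ref{thm:theta}(2) gives
$C_{mm'}\in\NN[\ee]$. The basis of $\VV$ dual to the $\varphi_m$ has the
required properties.
\end{proof}

\section{From graphs to traces}\label{sec:traces}

\subsection{Sweeping the torus}

Consider configurations of any number of particles on $N=2k$ sites.
We use two kinds of \emph{gates}. The gate $H_i$ either does nothing or
makes a particle hop from site $i$ to an empty site $i+1$. The gate
$D_i(p,q)$ has weight $p$ if site $i$ is empty and $q$ if it is full.
For a word in the gates, let $B_d(x)$ be its trace on configurations of
$k+d$ particles, with each hop from site $N$ weighted by $x$.

\begin{lemma}\label{lem:sweep}
Let $A_d$ be the rows of a bipartite graph on a torus. There are
$k\ge2$, integers $c,c'$, and a word in the gates with parameters among
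$0$, $1$, and the $y_e$, such that
\[
B_d(x)=x^{c+c'd}A_d(x)\qquad\text{for all }d .
\]
\end{lemma}

\begin{proof}
Write the torus as a space circle of class $v$ times a time circle of
class $u$. Replacing an edge by a path of three edges, with weights
$y_e,1,1$, does not change the $a_\alpha$. We may therefore assume that
all edges are strictly monotone in time, and that the vertices occur at
distinct nonzero times.

Call an edge \emph{forward} if time increases from its black end to its
white end, and \emph{backward} otherwise. At a given time, we represent
the edges crossing the space circle by sites in the same cyclic order.
A forward edge carries a particle when it is matched. A backward edge
carries one when it is unmatched. All other sites are \emph{idle}, and
each is prescribed to be full or empty. We begin with enough idle sites
that both kinds are always available. The number of particles of a
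matching in row $d$ is $d$ plus a constant. By adding idle sites, we
make this constant equal to $N/2$.

The gates $D_i(1,0)$ and $D_i(0,1)$ force a site to be empty or full.
Use them first to impose the states of the idle sites. Applying $H_i$
and then forcing site $i$ to be empty moves an idle empty site from
$i+1$ to $i$, past any neighbor. Applying $H_i$ and then forcing site
$i+1$ to be full moves an idle full site from $i$ to $i+1$. So we can
rearrange the idle sites freely. Carrying one empty site past all the
others rotates the ring by one step.

Now sweep past a black vertex. Its past edges are backward; make their
sites adjacent. Apply the gates $H_i$ between these sites from right to
left, and force all but the leftmost to be full. Those sites become
idle. This forbids two matched past edges, and leaves the leftmost site
full exactly when no past edge is matched. If there are no past edges,
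use an idle full site instead.

The future edges are forward. Place idle empty sites to the right of
our site, to make one site for each future edge, and apply the gates
between them from left to right. A particle, if present, reaches each
of these sites in exactly one way. If there are no future edges, force
our site to be empty and make it idle. These gates impose precisely the
matching condition at the vertex. At a white vertex, exchange full with
empty and left with right.

Insert one gate $D_i(1,y_e)$ on each forward edge and one gate
$D_i(y_e,1)$ on each backward edge. After a full period, the numbers of
idle sites of both kinds are restored, as one sees by applying particle
conservation to $M_0$. Return all sites to their initial positions.
Closed histories of the word are then in weight-preserving bijection
with perfect matchings.

The non-idle sites trace out a copy of $G$, with each vertex expanded
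into a tree. Its edges have the same cyclic order as those of $G$ at
every time. So it differs from $G$ by a homeomorphism of the torus
fixing $v$ and sending $u$ to $u+c'v$ for some $c'$. The difference of
two histories is the image of the difference of their matchings.
Intersecting it with the line between sites $N$ and $1$ shows that a
matching of class $\alpha+du+lv$ makes $l+c'd+c$ hops from site $N$,
for a constant $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Take the word from Lemma~\ref{lem:sweep}. Replacing $A_d$ by $B_d$ in
\eqref{eq:Delta} multiplies the $(p,q)$ entry by
$x^c\bigl((-1)^{c+c'}x^{c'}\bigr)^{q-p}$. So it multiplies the
determinant by $x^{cj}$, and it suffices to treat the determinant of the
$B_d$.

For the moment, make all gate parameters independent variables.
Represent $H_i$ by the matrix $1+F_i$, with $z=x$. Represent $D_i(p,q)$
by the diagonal matrix with $q/p$ in position $i$ and ones elsewhere.
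Let $R(x)\in GL_N$ be the product of these matrices along the word, and
let $\zeta$ be the product of the parameters $p$. On
$\bigwedge^{k+d}K^N$, the matrix $F_N$ makes a hop with coefficient
$(-1)^dx$. Hence
\[
B_d\bigl((-1)^dx\bigr)=\zeta\,e_{k+d}(R(x)),
\]
where symmetric functions are evaluated on eigenvalues. The dual
Jacobi--Trudi identity gives
\[
\det\Bigl(B_{q-p}\bigl((-1)^{q-p}x\bigr)\Bigr)_{p,q=1}^j
=\zeta^j s_{(j^k)}(R(x))
=\zeta^j\operatorname{tr}\bigl(R\mid V_j(x)\bigr).
\]
The product of these determinants over $x=x_1,\ldots,x_r$ is therefore
$\zeta^{rj}\operatorname{tr}(R\mid\VV)$.

Compute this trace in the basis of Theorem~\ref{thm:basis}. The gate
$H_i$ acts by $\sum_nF_i^n/n!$, which has entries in $\NN[\ee]$.
Together with its factor $p^{rj}$, the gate $D_i(p,q)$ acts diagonally.
Its entries are $p^{rj-w}q^w$, where $w\in\{0,\ldots,rj\}$ is the $i$th
coordinate of the weight. So the trace is a polynomial over $\NN$ in the
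$e_i$ and the gate parameters. Specializing the parameters to $0$, $1$,
and the $y_e$ completes the proof.
\end{proof}

\subsection{The remaining case}

Theorem~\ref{thm:surface} and the case $j=1$ of
Theorem~\ref{thm:torus} suggest a common generalization.

\begin{conjecture}\label{conj:all}
On every orientable surface, every line polynomial is elementary
positive in any number of colors.
\end{conjecture}

We have proved this on the torus, and for two colors on every surface.
We have also proved it on every surface after substituting positive
numbers for the edge weights. Indeed, if $A(x)=\prod_i(1+c_ix)$ with
$c_i>0$, then $\prod_aA(x_a)=\prod_iE(c_i)$. The coefficientwise
statement is not settled here even for a pair of pants. By
Example~\ref{ex:pants}, that case would imply Sokal's conjectured
coefficientwise form of Mal\'o's theorem; see \cite{AKOS}.

\end{document}
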